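\documentclass[reqno]{amsart}
\title[Vassiliev's spectral sequence in odd characteristic]{Vassiliev's spectral sequence for long knots in odd dimensions and non-formality of the little disks operads in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exa}[defi]{Example}
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\SL}{\mathcal{S}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
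\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tate}{\hat{H}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Embbar}{\overline{\mathrm{Emb}}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\CE}{\mathrm{CE}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
For every odd $d\geq 3$ and every odd prime $p$, we prove that Sinha's spectral sequence for the space of long knots modulo immersions in $\RR^d$ has a non-zero differential of length $1+(p-1)(d-1)$ over $\FF_p$. This is the shortest length allowed by a theorem of Boavida de Brito and Horel. It follows that for odd $d\geq 5$, Vassiliev's spectral sequence does not collapse modulo any odd prime, so his stable splitting conjecture fails at each of these primes. It also follows that for odd $d\geq 3$, the little $d$-disks operad is not formal as a planar operad in any odd characteristic.

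For the proof, we construct cycles in the Hochschild complex of the Poisson operad from cyclic $p$-fold coverings of Jacobi diagrams. When evaluated on a general linear Lie algebra of generic rank, they satisfy a linear relation, and the differential acts non-trivially on one of its coefficients.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Vassiliev \cite{vassiliev} studied the space $\Emb_c(\RR,\RR^d)$ of long knots through a filtered resolution of the discriminant. The resulting spectral sequence converges to the cohomology of this space for $d\geq 4$, and produces the finite type invariants for $d=3$. He conjectured that the filtration splits stably (see \cite{turchin0,LTV}). The sequence would then collapse at the first page for all coefficients, and for $d\geq4$ the cohomology of the knot space would be that of an explicit complex of diagrams. Lambrechts-Turchin-Voli\'c \cite{LTV} proved the collapse over the rationals for $d\geq 4$. They deduced it from formality of the little disks operads, by way of Sinha's spectral sequence \cite{sinha} for the space $\Embbar_c(\RR,\RR^d)$ of long knots modulo immersions.

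In characteristic $p$, Boavida de Brito-Horel \cite{BH2} proved for $d\geq 3$ that the differential $d_j$ of Sinha's sequence vanishes unless $j\equiv 1$ modulo $(p-1)(d-1)$. The non-zero higher differentials in the literature are confined to low dimensions. For $d=2$, they appear in work of Goodwillie \cite{goodwillie}, Salvatore \cite{salvatore} and Moriya \cite{moriya}. The last paper, which is our starting point, computes a $d_2$ in characteristic $2$ and a $d_3$ in characteristic $3$, and discusses the search for differentials when $d\geq 3$. Marino-Salvatore \cite{MS} then found one for $d=3$, $p=2$ by computer, and asked what happens in higher dimensions and in odd characteristic. We answer this for all odd $d$ and all odd $p$.

\begin{thm}[see section \ref{Sdiff}]\label{Tmain}
Let $d\geq 3$ be odd and $p$ an odd prime. Let $\EE_j$ be Sinha's spectral sequence for $H^*(\Embbar_c(\RR,\RR^d);\FF_p)$. Its differential $d_r$ is non-zero for
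\[
r=1+(p-1)(d-1).
\]
\end{thm}
So the first differential which \cite{BH2} does not exclude is present. In the range of convergence, this disproves Vassiliev's conjecture at every odd prime.
\begin{cor}\label{Cvassiliev}
Let $d\geq 5$ be odd and $p$ an odd prime. Vassiliev's spectral sequence for $H^*(\Emb_c(\RR,\RR^d);\FF_p)$ does not collapse at the first page. In particular, Vassiliev's filtration does not split stably, even after localization at $p$.
\end{cor}
A chain operad is formal if a zigzag of quasi-isomorphisms connects it with its homology. In positive characteristic, the symmetric group actions alone prevent formality of the little disks operad $E_d$ for $d\geq2$ (see \cite{CH}). The question is whether formality is recovered when these actions are forgotten. Salvatore \cite{salvatore} showed that it is not for $d=p=2$, and Boavida de Brito-Horel \cite{BH1} asked whether this is special to characteristic $2$.
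\begin{cor}\label{Cformal}
Let $d\geq 3$ be odd. Over any field of odd characteristic, $C_*(E_d)$ is not formal as a planar (non-symmetric) operad, with or without its operation of arity $0$.
\end{cor}

A differential of length $r$ involves diagrams whose size grows with $d$ and $p$, so we do not construct bounding chains as in \cite{moriya,MS}. We regard $d_r$ as the effect of a first order automorphism $\theta$ of the Poisson operad, and argue in three steps.

First, we construct cycles. A Jacobi diagram with an action of $\mathbb{Z}/p$ should give a family of knots over a lens space. The obstacle is that the action permutes the legs of the diagram, while the legs are ordered along the knot and cannot be symmetrized in characteristic $p$. We show that after inserting bubbles and taking iterated commutators, they can be symmetrized up to homotopies of any prescribed finite order.

Secondly, we evaluate these cycles on a Poisson algebra attached to $\mathfrak{gl}(V)$, where $V$ is a generic dualizable object. Three families of cycles satisfy a linear relation. One of its coefficients is a product of equivariant traces of cyclic permutations of $V^{\otimes p}$. The relation is assembled from $p$-th tensor powers, so it is unaffected by errors of first order, and it persists when the algebra is twisted by $\theta$.

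Thirdly, we show that twisting by $\theta$ changes this coefficient by a term involving the Dyer-Lashof class $\beta Q^1(\dim V)$. Hence $\theta$ cannot fix all of the cycles.

Several ingredients are borrowed. The Lie algebra of section \ref{Slie} is a universal form of the one in Kapranov's treatment of Rozansky-Witten invariants \cite{kapranov}; see also \cite{HV}. The bubble is Vogel's operator $t$ \cite{vogel}. Symmetrizing by means of a projection from an enveloping algebra to its Lie algebra is an idea of Mil'ner (see \cite{FP}). The $p$-th tensor power with values in Tate cohomology is Steenrod's construction, in the categorical form used for example in \cite{lonergan}.

Our method does not cover even $d$ or $p=2$. For even $d$ the bubble vanishes by symmetry, and for $p=2$ it vanishes on $\mathfrak{gl}(V)$.

The paper is organized as follows. In section \ref{Sdeform} we construct $\theta$. In sections \ref{Slie}--\ref{Scycles} we construct the cycles. In section \ref{Stest} we define the algebra on which they are evaluated, and in section \ref{Strace} we compute the variation of traces. We prove Theorem \ref{Tmain} in section \ref{Sdiff} and the corollaries in section \ref{Scor}.

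\subsection{Notation and Terminology}
\begin{enumerate}
\item Throughout, $d,p,r$ are as in Theorem \ref{Tmain}, $\kk=\FF_p$, and $m=1+(p-1)(d-3)$. Note that $r-1=m+2p-3$.
\item Complexes are graded homologically. They also carry a \emph{weight} in $\frac12\mathbb{Z}$, which produces no signs. Unless we say \emph{strict}, categories, operads and algebras are understood in the $\kk$-linear $\infty$-categorical sense \cite{lurie}, and $\Hom$ is the mapping complex. The unit object is $\one$.
\item $G=\mathbb{Z}/p$, with generator $g$. For a complex $X$ with a $G$-action, $\Tate^*(X)$ is its Tate cohomology. It vanishes on complexes induced from the trivial group, and $\Tate^*(\kk)=\kk[u^{\pm1}]\otimes\Lambda[v]$ with $u\in\Tate^2$, $v\in\Tate^1$. A \emph{norm} is an element, or a map, of the form $\sum_a g^ax$. We let $G$ permute the factors of $X^{\otimes p}=X^{\otimes G}$.
\item A \emph{twisted} (Lie, Hopf) algebra is a strict (Lie, Hopf) algebra in symmetric sequences of complexes, regarded as functors of a finite set. $\Lie(S)\subset\Ass(S)$ are the multilinear Lie and associative words in letters $x_i$, $i\in S$.
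\end{enumerate}

\section{A first order automorphism of the Poisson operad}\label{Sdeform}
\begin{defi}\label{Dpoisson}
Let $P=H_*(E_d)$ be the operad of unital Poisson algebras. We give $H_{w(d-1)}$ weight $w$ and lower its degree by the even number $w(d-3)$. The bracket then has weight $1$ and degree $2$. The module $P(S)$ is the sum over the partitions of $S$ of the products $\bigotimes_{\text{blocks }\alpha}\Lie(\alpha)$. Let $\mu\in P(G)$ be the $p$-fold product.

Let $K$ be the normalized Hochschild complex of $\Ass\to P$. Its part of arity $l$ is spanned by the partitions of $\{1,\dots,l\}$ without singletons. An element of arity $l$ and weight $w$ has degree $2w-l\geq 0$.
\end{defi}
Sinha's sequence is dual to the spectral sequence of the Hochschild complex of $C_*(E_1)\to C_*(E_d)$, filtered by arity (see \cite{sinha,moriya}). In particular $\EE_2$ is dual to $H_*(K)$. Let $\eps$ have degree $m$ and weight $1-p$, with $\eps^2=0$, and write $X[\eps]=X\otimes\kk[\eps]$.

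\begin{prop}\label{Ptheta}
There is an automorphism $\theta$ of the $\kk[\eps]$-linear operad $P[\eps]$ under $\Ass[\eps]$, equal to the identity modulo $\eps$, with the following properties.
\begin{enumerate}
\item In Tate cohomology, $\theta(\mu)=\mu+\eps\mu'$ with $0\neq\mu'\in\Tate^m(P(G))$.
\item If $d_r=0$, then $\theta$ acts as the identity on $H_*(K)[\eps]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\PP$ be the Rees operad of the Postnikov filtration. Its part of weight $w\in\mathbb{Z}$ is $\tau_{\geq w(d-1)}C_*(E_d)[-w(d-3)]$. It is an operad over $\kk[\xi]$, where $\xi$ has weight $-1$ and degree $d-3$, and $\PP/\xi\simeq P$.

We first trivialize $\PP/\xi^{p-1}$ by the weight argument of \cite{CH,BH1}. Let $a$ generate $\kk^\times$. By Theorem E of \cite{BH1}, the operad $C_*(E_d)$ has an automorphism acting on $H_{w(d-1)}$ by $a^w$. It acts on $\PP$. On $P$ it is multiplication by $a^w$ in weight $w$, since each weight of $P$ lies in a single degree. The lifts of an operad with an automorphism from $\kk[\xi]/\xi^j$ to $\kk[\xi]/\xi^{j+1}$ are governed by the homotopy fixed points of the automorphism on the derived derivations of $P$ of weight $j$. It acts there by $a^j$, so these fixed points vanish for $0<j<p-1$. Thus $\PP/\xi^{p-1}\simeq P\otimes\kk[\xi]/\xi^{p-1}$. We may take this equivalence under $\Ass\simeq C_*(E_1)$, because at each step the lifts of the map from $\Ass$ form a torsor under the weight $j$ part of $H_{-2-j(d-3)}(K)=0$.

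Put $\Lambda=\kk[\xi]/\xi^p$ and $\Lambda'=\Lambda\oplus\kk\eps$, where $\eps$ has boundary $\xi^{p-1}$ and $\xi\eps=0$. Then
\[
\Lambda'\simeq\kk[\xi]/\xi^{p-1},\qquad \Lambda'/(\xi)=\kk[\eps],\qquad \Lambda=\Lambda'\times_{\kk[\eps]}\kk .
\]
Let $\theta$ be the base change to $\kk[\eps]$ of the trivialization $P\otimes\Lambda'\simeq\PP\otimes_{\kk[\xi]}\Lambda'$. Let $x$ be a class in $H_*(K)$ or in $\Tate^*(P(G))$. By the Mayer-Vietoris sequence of the pullback, $\theta x=x$ if and only if the constant lift of $x$ to $\Lambda'$ extends to $\Lambda$.

The weight $0$ part of $\PP(G)/\xi^p$ is $C_*(E_d(p))$. It has no Tate cohomology, since $G$ acts freely on the finite dimensional manifold of configurations. The class $\mu\in\Tate^0(P(G))$ is non-zero, so it does not lift. This proves part 1.

If $d_r=0$, then $d_2,\dots,d_r$ all vanish by \cite{BH2}. So the spectral sequence of any $p$ consecutive non-zero rows degenerates. The Hochschild homology of $\PP/\xi^p$ therefore surjects onto that of $\PP/\xi^{p-1}$, which proves part 2.
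\end{proof}

\section{A Lie algebra behind the Hochschild complex}\label{Slie}
For a $P$-algebra $A$ in a presentable symmetric monoidal category, let $\CC(A)$ be the \emph{opposite} of the category of modules over the commutative algebra $A$. The universal example is $A=P$ in the category of right $P$-modules.

\begin{defi}
In the universal example, let $B=\bigoplus_l A\otimes(A/\kk)[1]^{\otimes l}$ be the normalized Hochschild chain complex. It is a strict commutative Hopf algebra over $A$ under shuffle and deconcatenation. Let $Q$ be its Lie coalgebra of indecomposables. Let $\CC_s$ be the opposite of the strict dg category of tensor products over $A$ of copies of $B$ and $Q$.

In $\CC_s$ we denote $B$ by $U$ and $Q$ by $\fg$. Thus $U$ is an associative algebra, $\fg\to U$ is a map of Lie algebras, and $\Hom(\one,U)=K$. The \emph{Casimir} $C:\one\to\fg\otimes\fg$ is given by the map $Q\otimes_AQ\to A$ which sends $[a]\otimes[b]$ to $\pm\{a,b\}$ and longer words to zero. It is a symmetric cycle of degree $0$ and weight $1$.
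\end{defi}
The modules $B$ and $Q$ are filtered by free $A$-modules, so their tensor products are derived ones. Hence there is a symmetric monoidal functor $\CC_s\to\CC(A)$ for every $P$-algebra $A$. We keep the names $U,\fg,C$ for the images. In $\CC(A)$, $\Hom(\one,U)$ is the Hochschild cochain algebra of $A$, and $U$ acts on every object through the bar resolution. We write morphisms as if objects had elements, with $C=e_i\otimes e^i$.

\begin{lem}\label{Linv}
The Casimir is invariant in $H_0\CC_s$, that is, $[x,e_i]\otimes e^i+e_i\otimes[x,e^i]=0$.
\end{lem}
\begin{proof}
We use the bracket on the bar construction of a Poisson algebra (cf.\ \cite{fresse}). Let $H:B\otimes_AB\to B$ be the $A$-linear map sending two words to the signed sum of their shuffles in which exactly one letter $a$ of the first and one letter $b$ of the second are merged into $\{a,b\}$. In the boundary of $H$, the terms from inner faces cancel by the Leibniz rule. The terms from outer faces cancel, except when the merged letter is first or last. Read in $\CC_s$, the remaining terms are the commutator of $C$ with the coproduct $U\to U\otimes U$. As $H$ is a biderivation for the shuffle product, it descends to a map $Q\otimes_AQ\to Q$, which is the required homotopy.
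\end{proof}

For an associative word $w$, let $\ad(w)$ be the corresponding composite of adjoint actions. Put
\[
t(x)=[e_i,[e^i,x]],\qquad \pi(w)=-[e_i,\ad(w)e^i].
\]
By antisymmetry, the Jacobi identity and Lemma \ref{Linv}, the following hold in $H_0\CC_s$, where $L$ is a Lie word:
\begin{equation}\label{Et}
t[x,y]=[tx,y]=[x,ty],\qquad \pi(L)=t(L),\qquad [\pi(w),y]=\pi(wy-yw).
\end{equation}

\section{Symmetrization up to homotopy}\label{Ssym}
Let $\fl$ be a twisted Lie algebra with $\fl(\emptyset)=0$, and $\UU(\fl)$ its enveloping twisted Hopf algebra. The Poincar\'e-Birkhoff-Witt (PBW) theorem holds for $\fl$ in every characteristic \cite{stover}. Namely, $\UU(\fl)(S)$ has a filtration $F_j$ whose $j$-th quotient is the sum, over the partitions of $S$ into $j$ blocks $\alpha$, of $\bigotimes_\alpha\fl(\alpha)$. If $S$ is ordered, multiplying in the order of the least elements of the blocks splits the filtration compatibly with the coproducts $\Delta_{S',S''}$.

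\begin{defi}
For a non-empty finite set $I$, let $\fr(\fl)(I)\subset\UU(\fl)(I\times G)$ be the common kernel of the maps $\Delta_{I'\times G,I''\times G}$, where $I=I'\sqcup I''$ and $I',I''\neq\emptyset$. It is a $G$-subcomplex containing $\fl(I\times G)$. Being the primitive part of $I\mapsto\UU(\fl)(I\times G)$, the sequence $\fr(\fl)$ is closed under commutators.
\end{defi}

\begin{lem}\label{Lr}
The functor $\fr$ preserves surjections and quasi-isomorphisms. The inclusion of $F_p\cap\fr(\fl)(I)$ in $\fr(\fl)(I)$ is an isomorphism on $\Tate^*$, and there is a natural isomorphism
\[
\Tate^*\bigl(\fr(\fl)(I)/\fl(I\times G)\bigr)\cong\bigoplus_{a\in G^I/G}\Tate^*(\fl(I)^{\otimes p}).
\]
\end{lem}
\begin{proof}
By the splitting above, the associated graded of $\fr(\fl)(I)$ is the sum over the partitions of $I\times G$ which refine no decomposition $(I'\times G,I''\times G)$. This proves the first claim. If such a partition is fixed by $G$, its blocks form a single orbit. So either it has one block, or it has the $p$ blocks $\{(i,a_i+j)\mid i\in I\}$, $j\in G$, for some $a\in G^I$. The other partitions contribute induced complexes.
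\end{proof}

Apply this to $\fl=\Lie$ and a one point set $I$. Since $\Ass(G)$ is free over $\kk G$, each $\Tate^j(\Lie(G))$ is one dimensional. Moreover, we can fix an element
\[
s\in\Ass(G)\quad\text{with coefficient sum $1$, such that}\quad L:=(g-1)s\in\Lie(G).
\]
\begin{exa}
For $p=3$ we may take $s=\frac12(x_0x_1x_2+x_2x_1x_0)$. Then $L=\frac12[[x_1,x_2],x_0]$.
\end{exa}

\begin{defi}
Let $\fh$ be the twisted Lie algebra with $\fh(S)=\tau_{\geq0}\Hom_{\CC_s}(\fg^{\otimes S},\fg)$ for $S\neq\emptyset$, and $\fh_k=\tau_{\leq k}\fh$. In particular $\fh_0=H_0\fh$. The letter $x_j$ stands for the identity in $\fh(\{j\})$. Set
\[
c_0=s(tx_0,\dots,tx_{p-1})-t^{p-1}\pi(s)\quad\in\UU(\fh_0)(G).
\]
Let $I_0$ be a point and $I_{k+1}=I_k\sqcup I_k$. Let $c_{k+1}\in\fr(\fh_0)(I_{k+1})$ be the commutator of two copies of $c_k$.
\end{defi}

\begin{lem}\label{Lc}
The element $c_k$ is $G$-invariant, and $\ad(c_k)y\in\fh_0((I_k\times G)\sqcup\{y\})$ is a norm.
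\end{lem}
\begin{proof}
Since $\ad$ is multiplicative, it suffices to treat $k=0$. By (\ref{Et}) we have $(g-1)c_0=t^pL-t^{p-1}\pi(L)=0$ and
\[
\ad(c_0)y=t^{p-1}\pi\bigl(\ad(s)y-sy+ys\bigr).
\]
The argument of $\pi$ is invariant, because $\ad(L)y=Ly-yL$. It lies in the free $\kk G$-module $\Ass(G\sqcup\{y\})$, so it is a norm.
\end{proof}

\begin{prop}\label{Plift}
The class of $c_k$ lies in the image of $\Tate^0(\fr(\fh_k)(I_k))\to\Tate^0(\fr(\fh_0)(I_k))$.
\end{prop}
\begin{proof}
We use induction on $k$. Put $I=I_k$ and $\fl=\fh_{k+1}$, and let $J=H_{k+1}\fh\subset\fl$ be the cycles of top degree. Then $J$ is an ideal, $[J,J]=0$, and $\fl/J\to\fh_k$ is a quasi-isomorphism. So $c_k$ lifts to a class $c\in\Tate^0(\fr(\fl/J)(I))$.

The surjection $\fl(I)\to(\fl/J)(I)$ is onto in homology, so it has a section as a map of complexes. Its $p$-th tensor power thus has an equivariant section. By Lemma \ref{Lr}, $c$ lifts to a class $x\in\Tate^0(\fr(\fl)(I)/J(I\times G))$. Let $o\in\Tate^1(J(I\times G))$ be the coboundary of $x$. Let $I',c',x',o'$ be a second copy of these data, and let $\mathfrak n$ be the kernel of $\fr(\fl)(I\sqcup I')\to\fr(\fl/J)(I\sqcup I')$. The obstruction to lifting $[c,c']$ to $\fr(\fl)$ is
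\[
[o,x']+[x,o']\in\Tate^1(\mathfrak n).
\]
The two commutators are defined since $[J,J]=0$. By symmetry, it is enough to show $[x,o']=0$.

For $w\in\fr(\fl)(I)$ and $y\in J(I'\times G)$, we have
\[
[w,y]=\ad(w)y+\sum\pm\bigl(\ad(w_{S'})y\bigr)\,w_{S''}.
\]
The sum runs over the decompositions $I\times G=S'\sqcup S''$ into non-empty sets, and $\Delta_{S',S''}w=w_{S'}\otimes w_{S''}$. The terms with $G$-invariant $S'$ vanish by the definition of $\fr$. Every other term is a chain map with values in $\mathfrak n$. Indeed, $\ad(w_{S'})y$ is primitive, so a coproduct along a decomposition of $I\sqcup I'$ can only split off from $w_{S''}$ a proper $G$-invariant subset of $I\times G$, and this gives zero by coassociativity. The group $G$ permutes these terms freely. So their sum is a norm, and it induces the zero pairing in Tate cohomology.

The first term depends only on the image $\bar w$ of $w$ in $\fr(\fh_0)(I)$. It is obtained by substituting $y\in H_{k+1}\fh$ into the operation $\ad(\bar w)\in H_0\fh$. The Tate class of $\ad(c_k)$ is zero by Lemma \ref{Lc}. Thus $[x,o']=0$.
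\end{proof}

\section{Cycles from cyclic coverings}\label{Scycles}
For a symmetric monoidal category $\CC$, let $\CC^t$ be the following additive symmetric monoidal $1$-category. Its objects are the objects of $\CC$ with a $G$-action, and its groups of morphisms are $\Tate^0(\tau_{\geq0}\Hom(X,Y))$. The element $g$ acts on every object, as a monoidal natural automorphism. The rule $X\mapsto X^{\otimes p}$ defines a symmetric monoidal functor $H_0\CC\to\CC^t$. This functor is additive, because the cross terms of $(f+f')^{\otimes p}$ form a norm.

In particular, $\mathbf g=\fg^{\otimes p}$ is a Lie algebra with a Casimir in $\CC_s^t$, for which we use the same symbols as before. Let $\gamma$ be the action of $g$ on $\mathbf g$.

\begin{defi}\label{Dz}
For an endomorphism $\alpha$ of $\mathbf g$, put $\Phi(\alpha)(x)=[e_i,\alpha[e^i,x]]$. We set
\[
\phi_a=\Phi(\gamma^a),\quad \phi=\sum_{a\in G}\phi_a,\quad
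\psi_1=\Phi(\phi_1)-\tfrac12\phi_0\phi_1,\quad \psi_2=2(2-\gamma-\gamma^{-1}).
\]
Define $\delta_k:\mathbf g\to\mathbf g^{\otimes I_k}$ by $\delta_0=1$ and $\delta_{k+1}(x)=\delta_k(e_i)\otimes\delta_k[e^i,x]$.

\emph{From now on we fix $k=r-1$}, and a lift $\tilde c$ of $c_k$ as in Proposition \ref{Plift}. Put
\[
F(\alpha)=(\delta_k\phi\alpha\otimes\delta_k)C\ :\ \one\to\mathbf g^{\otimes I_{k+1}}.
\]
The product of two copies of $\tilde c$ gives a class in $\Tate^0(\tau_{\leq k}\tau_{\geq 0}\Hom(\mathbf g^{\otimes I_{k+1}},U))$. Composing it with $F(\alpha)$, we obtain
\[
z(\alpha)\in\Tate^0(\tau_{\leq k}K)=\bigoplus_{0\leq j\leq k}H_j(K)\otimes\Tate^j(\kk).
\]
Let $z_0\in H_0(K)$ be the component of $z(1)$ with $j=0$.
\end{defi}
Pictorially, a composite of brackets, Casimirs and powers of $\gamma$ is a $G$-covering of a Jacobi diagram, and the powers of $\gamma$ record its monodromy. We will show that $\theta$ moves a component of $z(1)$, $z(\psi_1)$ or $z(\psi_2)$. The next lemma explains the choice of $\psi_1$ and $\psi_2$.

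\begin{lem}\label{Lgl}
Let $W$ be a dualizable object of $\CC^t$, and put $N_a=\tr(g^a|W)$. Replace $\mathbf g$ by $W\otimes W^*$, with the commutator bracket, the Casimir dual to the trace form, and $\gamma(x)=gxg^{-1}$. Then $\phi(\psi_1+\psi_2)=2N_1N_{-1}\phi$.
\end{lem}
\begin{proof}
Let $g_L,g_R$ be the left and right multiplications by $g$, and $T_{a,b}(x)=\tr(g^ax)g^b$. From $e_ixe^i=\tr(x)$ and $\tr(e_ix)e^i=x$ we get
\[
\Phi(g_L^ag_R^b)=N_ag_R^b+N_bg_L^a-T_{a,b}-T_{b,a},\qquad \Phi(T_{a,b})(x)=[[x,g^a],g^b].
\]
In particular $\phi_1=N_1g_R^{-1}+N_{-1}g_L-T_{1,-1}-T_{-1,1}$ and $\Phi(T_{1,-1}+T_{-1,1})=\psi_2$. Modulo the span of the $T_{a,b}$, we have $\phi_0\phi_1\equiv2N_0\phi_1$ and
\[
\Phi(\phi_1)+\psi_2\equiv N_1(N_0g_R^{-1}+N_{-1})+N_{-1}(N_1+N_0g_L)\equiv N_0\phi_1+2N_1N_{-1}.
\]
Finally $\phi T_{a,b}=0$, because
\[
\phi(g^b)=\sum_a\bigl(N_ag^{b-a}+N_{-a}g^{a+b}-N_{a+b}g^{-a}-N_{b-a}g^a\bigr)=0.\qedhere
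\]
\end{proof}

\section{A Poisson algebra attached to $\mathfrak{gl}(V)$}\label{Stest}
\begin{defi}
Let $\Bord$ be the symmetric monoidal $\infty$-category of oriented $1$-dimensional bordisms. Let $\eta$ have degree $0$ and weight $\frac12$, and let $M$ be a large integer. Let $\DD$ be the category of presheaves on $\Bord$ with values in complexes of $\kk[\eta]/\eta^M$-modules, with the Day convolution. Let $V_0\in\DD$ be represented by the positive point. Put $\fa=V_0\otimes V_0^*$, shifted to weight $\frac12$. We give $\fa$ the bracket $\eta(xy-yx)$, and let it act on $V_0$ by $\eta$ times the usual action. Let $C_0:\one\to\fa\otimes\fa$ be dual to the trace form.
\end{defi}
The endomorphisms of $\one\in\DD$ are $R\otimes\kk[\eta]/\eta^M$, where $R=C_*(\coprod_nB(S^1\wr\Sigma_n))$ and $n$ counts circles. The homology of a free $E_\infty$-space is a free graded commutative algebra on Dyer-Lashof operations \cite[I.4]{CLM}. This applies to $H_*(R)$. Among its generators are the class $N$ of one circle, and the class $\beta Q^1N$ of degree $2p-3$, which has $p$ circles.

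For a tensor product $X$ of copies of $V_0$ and $V_0^*$, we use the Chevalley-Eilenberg complex
\[
\CE(X)=\bigoplus_n(\fa[1]^{\otimes n})_{h\Sigma_n}\otimes X.
\]
The coalgebra $\CE(\one)$ has a cobracket: apply the coproduct, and multiply one end of $C_0$ into each factor. This makes $\CE(\one)$ a $P$-coalgebra. Since $\DD$ is not strict, we explain how such formulas are to be read.

Suppose that we have formulas for differentials on some complexes $\CE(X)$, and for maps from each of them to tensor products of such complexes. Suppose that their components are integral combinations of bordisms, and that no composite of these bordisms contains a closed circle. Let $\mathcal F$ be the symmetric monoidal $1$-category whose objects are the lists of summands of the given complexes, and whose morphisms are these composites, together with permutations. The components of the mapping spaces of $\Bord$ without closed circles are contractible. So we have a symmetric monoidal functor $\mathcal F\to\Bord$, unique up to a contractible choice.

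Form the complexes $\CE(X)$ in strict presheaves on $\mathcal F$, with strict coinvariants. Suppose also that the permutations of the target factors $\fa[1]$ act freely on morphisms. The coinvariants are then homotopy coinvariants, and over $\mathbb{Z}$ they are free on orbits of bordisms. Hence they satisfy every identity which holds for rational vector spaces $V_0$ of large dimension. Left Kan extension carries the resulting strict structures and chain homotopies to $\DD$.

These hypotheses hold for the $P$-coalgebra structure. Its components multiply factors $\fa$ within one complex, or divide one complex into two while inserting at most one $C_0$ between the two. Different complexes are never merged. So the inserted copies of $C_0$ form a forest on the set of target complexes, and the bordism has neither closed circles nor symmetries. They also hold for each identity in the next lemma, if the sources and targets of the maps in it are counted as separate complexes. The only additional operations let factors act on $X$, apply a single duality map or product to $X$, insert $C_0$ into $X$, or move factors of $X$ into new complexes, with the two ends of an inserted $C_0$ going to different ones.

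Choose a small stable full monoidal subcategory $\DD_0\subset\DD$ containing the objects above and their $\eta$-adic subquotients. Put $\mathcal A=\mathrm{Ind}(\DD_0^{op})$. \emph{From now on $A$ denotes $\CE(\one)$, regarded as a $P$-algebra in $\mathcal A$.} As a commutative algebra it has an augmentation $A\to\one$. Each $\CE(X)$ is an $A$-module with fiber $X$. Morphisms of $\CC(A)$ have the same direction as those of $\DD$.

\begin{lem}\label{Lkappa}
The object $V=\CE(V_0)$ is dualizable in $\CC(A)$. Let $E=V\otimes V^*$, with the commutator bracket and the Casimir $C_E$ dual to the trace form. Let $\rho:\fg\to E$ be the action on $V$. There is a morphism $\kappa:E\to\fg$ such that, in $H_0\CC(A)$,
\[
C=(\kappa\otimes\kappa)C_E,\qquad [\kappa x,\kappa y]=\eta\,\kappa[x,y],\qquad \rho\kappa=\pm\eta .
\]
\end{lem}
\begin{proof}
The $\eta$-adic filtration of $\CE(X)$ is finite, and its quotients are free $A$-modules. So the natural map $\CE(X)\otimes_A\CE(Y)\to\CE(X\otimes Y)$ is an equivalence. The duality maps of $V_0$ therefore make $V$ dualizable, and $E\simeq\CE(\fa)$ up to a shift of weight.

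The rest is the usual computation of Atiyah classes with a connection (cf.\ \cite{kapranov}), which we write in the direction of $A$-modules. The algebra $A$ consists of the functions on $\fa[1]$, and $\CE(\fa)$ is its shifted module of $1$-forms. Each $\CE(X)$ has the trivial connection $\nabla$, whose commutator with the differential is the action of $\fa$ on $X$. Define $\kappa:Q\to\CE(\fa)$ by $[a]\mapsto\pm\nabla a$, and by zero on longer words. The first identity is the definition of the Poisson bracket. The map $[a]\mapsto\nabla\nabla a$ is a homotopy for the second: its boundary is the cobracket of $Q$ on words of length two, and the adjoint action on words of length one. This fixes the sign of $\kappa$. On the bar resolution of $V$, $\nabla$ is a homotopy for the third.
\end{proof}

Restriction to the module $\one$ gives a map of algebras $\Hom_{\CC(A)}(\one,U)\to\End_A(\one)$.

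\begin{lem}\label{Lregular}
In weights less than $M/2$, $H_*(\End_A(\one))$ agrees with a non-negatively graded $\kk[\eta]$-algebra $\mathcal H$ which does not depend on $M$. Neither $\eta$ nor the image of $z_0$ is a zero divisor in $\mathcal H$.
\end{lem}
\begin{proof}
The algebra $\End_A(\one)$ is given by the cobar construction of $\CE(\one)$, which is finite in each weight. So it is $\Hom_\DD(\one,\UU(\fa))$. Here the enveloping algebra is obtained by transport from the strict twisted example, in which $\fa$ is the non-unital associative operad. Let $\mathcal H$ be its homology, formed over $\kk[\eta]$.

In the twisted example the PBW filtration splits. Indeed, the retraction $\UU(\fa)\to\fa$, $a_1\cdots a_n\mapsto\eta^{n-1}a_1\cdots a_n$, extends to a coalgebra map to the symmetric algebra, which is the identity on the associated graded. So
\[
\mathrm{gr}\,\mathcal H=H_*(R)[\eta]\otimes\bigoplus_nH_*(\Sigma_n;\kk\Sigma_n),
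\]
where $\Sigma_n$ acts by conjugation. The second factor is the homology of the free $E_\infty$-space on $\coprod_{n\geq1}B\mathbb{Z}/n$. Thus $\mathrm{gr}\,\mathcal H$ is free graded commutative. Its degree $0$ part is $\kk[\eta,N,\tr x,\tr x^2,\dots]$. It suffices to show that $z_0$ has a non-zero symbol in this ring. Up to a power of $\eta$, this is a computation with the $\mathfrak{gl}_N$ weight system.

Norms pair to zero with the invariant element $F(1)$. By Lemma \ref{Lr} we may therefore assume that $c_k\in F_p$, and we only need the components of its symbol at the invariant partitions $a\in G^{I_k}/G$. These are given by iterated coproducts, which are multiplicative. Let $\omega$ be the Lie word of the complete binary tree with leaves $I_k$. By induction on $k$ and additivity of the $p$-th tensor power, the component at $a$ is, modulo norms,
\[
\prod_{j\in G}\omega\bigl((tx_{i,a_i+j})_{i\in I_k}\bigr).
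\]
Let $\Gamma$ be the Jacobi diagram $(\omega t^{\otimes I_k}\delta_kt\otimes\omega t^{\otimes I_k}\delta_k)C$, formed in $\fg$. It is connected, with two legs and $\ell=2^{k+2}-1$ loops. We have shown that the symbol of $z_0$ in $F_{2p}/F_{2p-1}$ is the sum of the values of certain $G$-coverings of $\Gamma$. They are indexed by two elements of $G^{I_k}/G$ and by the summand $\phi_a$ of $\phi$. Exactly one of them is the trivial covering.

The value of a diagram is a signed sum over its ribbon structures, with a factor $N$ for each boundary circle without legs \cite{barnatan}. If every component has a leg, the degree in $N$ is at most the first Betti number. For a covering of $\Gamma$ with $n$ components this number is $p(\ell-1)+n$. So only the trivial covering contributes to $N^{p\ell}$. By (\ref{Et}), $\Gamma=(t^\ell\otimes1)C$, and its value is $2^\ell N^{\ell-1}(N\tr x^2-(\tr x)^2)$. The coefficient of $N^{p\ell}$ is thus $(2^\ell\tr x^2)^p\neq0$.
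\end{proof}

\section{Variation of traces}\label{Strace}
\begin{defi}
Let $A_\eps=\theta^*(A[\eps])$. It is a $P$-algebra in the $\kk[\eps]$-modules of $\mathcal A$. It reduces to $A$ modulo $\eps$, and its underlying associative algebra is $A[\eps]$. So $V_\eps=V[\eps]$ is an $A_\eps$-module. It is dualizable, since dualizability of a module depends only on the associative structure \cite[4.6.2]{lurie}. We put
\[
N_a=\tr(g^a|V_\eps^{\otimes p})\in\End_{\CC(A_\eps)^t}(\one).
\]
\end{defi}
Our aim is to compute the $\eps$-part of $N_1N_{-1}$. Let $\SL$ be the weight $p-1$ part of $\Hom_{\CC_s}(\one,U^{\otimes G})$. It is the analogue of $K$ for $p$ strands, which $G$ permutes. The group $H_0(\SL)$ is spanned by chord diagrams. The $\mathfrak{gl}$ weight system maps it to $\kk[N][\Sigma_p]$, sending a chord between two strands to their transposition.

\begin{lem}\label{Lstrands}
Each $\Tate^j(\SL)$ is one dimensional. There is a $G$-summand $\SL'\subset\SL$ with homology only in degree $0$, and an invariant element $h\in H_0(\SL')$ which generates $\Tate^0(\SL)$. The coefficients $h_a\in\kk$ of $g^a$ in the $\mathfrak{gl}$ weight of $h$ satisfy $h_{-1}=-h_1\neq0$.
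\end{lem}
\begin{proof}
The complex $\SL$ is a sum over finite sets of points on the strands and their partitions without singletons. In a summand fixed by $G$, the action on points is free. A free orbit of blocks has weight at least $p$, and a fixed block has weight at least $p-1$. So the only fixed summand has one point on each strand and one block. It is $\Lie(G)$, which proves the first claim.

Let $\SL'$ be spanned by the partitions which connect all of the strands. This is a summand. Order the points strand by strand. The dual of $\SL'$ has a basis of monomials in the Arnold classes $\omega_{ab}$, $a<b$, with distinct upper ends $b$. Each monomial defines a tree on the set of strands. The differential merges adjacent points. If two upper ends are merged, rewriting by the 3-term relation lowers the sum of the numbers of the strands carrying the upper ends.

Filter by this sum. The associated graded is a sum, over trees, of tensor products, over strands, of the following complexes: the Borel-Moore cellular chains of the space of positions of the half-edges on the strand, where upper ends may not coincide. The components of this space are open and convex. So its homology lies in the top dimension, which corresponds to degree $0$ in $\SL'$.

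Let $T$ be the module of trivalent trees with legs labeled by $G$, modulo antisymmetry and the Jacobi identity. Rooting at a leg $j$ identifies $T$ with $\Lie(G-\{j\})$. Placing a Casimir on each of the other legs gives a map $T\to H_0(\SL')$, which is independent of $j$ by Lemma \ref{Linv}. For $h\in T$, the numbers $h_{1}$ and $h_{-1}$ are, in some order, the coefficients of $x_1\cdots x_{p-1}$ and of its reverse in $h$ rooted at $0$. They are opposite, since $p-1$ is even. They vanish on norms. So it remains to find an invariant $h\in T$ for which they are non-zero.

We use the standard sequence
\[
0\to T\to\bigoplus_{j\in G}\Lie(G-\{j\})\to\Lie(G)\to0,
\]
whose maps are the rootings and $(\ell_j)\mapsto\sum_j[x_j,\ell_j]$. It is exact at the ends, and in the middle by counting dimensions. Write $L=(g-1)s=\sum_j[x_j,\ell_j]$. The norm of $L$ is zero, so the norm of $(\ell_j)$ is an invariant element $h\in T$. Let $s_j$ be the coefficient of $x_jx_{j+1}\cdots x_{j+p-1}$ in $s$, and $a_j$ that of $x_{j+1}\cdots x_{j+p-1}$ in $\ell_j$. Comparing coefficients in $L$ gives $a_j-a_{j-1}=s_{j-1}-s_j$. Hence the coefficient of $h$ in question is $\sum_ja_j=-\sum_js_j$.

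The image of $s$ in the span of cyclic words is invariant, and it has coefficient sum $1$. So one of the $G$-fixed cyclic words $(x_0x_ax_{2a}\cdots)$ has a non-zero coefficient. In the construction of $h$ we may relabel $s$ by an automorphism of $G$, so we may assume $a=1$. Then $\sum_js_j\neq0$.
\end{proof}

Let $\iota=\partial/\partial v$, acting on the cohomology of $G$ with trivial coefficients and on its Tate version.

\begin{lem}\label{Lcartan}
Let $X$ be a dualizable object with a $G$-action in a stable symmetric monoidal category. Let $X_\eps$ be an equivariant deformation of $X$ over $\kk[\eps]$, with class $c\in H^{m+1}(G;\End X)$. Then
\[
\tr(g^a|X_\eps)=\tr(g^a|X)\pm\eps\,a\,\iota\tr(g^ac)
\]
in $H^0(G;\End(\one)[\eps])$. The sign does not depend on $a$.
\end{lem}
\begin{proof}
We work in the category of objects with a $G$-action, and put $f=g^a$. The trace extends to a circle invariant map on the Hochschild homology of $\End X$ \cite{AF} (see also \cite{HSS}). So it kills the image of Connes' operator $\mathrm d$. If an automorphism $y$ commutes with an endomorphism $x$, the loop which $y$ induces at $\tr(x)$ is $\tr(xy^{-1}\mathrm dy)$.

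Let $\eps'$ be a square-zero variable of degree $m+1$. Then $\kk[\eps]=\kk\times_{\kk[\eps']}\kk$, and $X_\eps$ is glued from two copies of $X$ along $1+\eps'c$. So the variation of $\tr(f)$ is $\pm\tr(f\,\mathrm dc)$. By naturality of $f$, the elements $f$ and $c$ define a map of associative algebras $\kk[f^{\pm1}]\otimes\kk[c]\to\End X$. In the Hochschild homology of the source we have $\mathrm d(fc)=f\,\mathrm dc+c\,\mathrm df$. Thus $\tr(f\,\mathrm dc)=-\tr(c\,\mathrm df)$, which is minus the loop induced by $f$ at $\tr(fc)$.

Now $f$ is a symmetric monoidal automorphism of the identity functor. So this loop comes from the circle action on $C^*(BG;\End\one)$ defined by the central element $g^a$. The operator of this action is $a\iota$.
\end{proof}

\begin{prop}\label{Pvariation}
Apply the augmentation $A[\eps]\to\one[\eps]$ to $N_1N_{-1}$. The coefficient of $\eps$ in the result has a non-zero component in $\eta^{2p-2}H_{2p-3}(R)$.
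\end{prop}
\begin{proof}
We begin with two observations on the universal algebra $A'=P$ and its twist $A'_\eps$.

The trace of an endomorphism of a dualizable module is its Hattori-Stallings trace, followed by the multiplication from the Hochschild chains to the algebra. The former depends only on the associative structure. The change in the latter under $\theta$ is a class of degree $-m$ in the complex of all maps of right $P$-modules $B\to A'$. A map of weight $w$ on $A'\otimes(A'/\kk)[1]^{\otimes l}$ has degree $2w-l\geq0$. So this change is zero.

The $p$-fold product of $A'_\eps$ is an equivariant map of associative algebras $A'^{\otimes p}[\eps]\to A'[\eps]$, which deforms $\mu$. Such deformations are classified by equivariant derived derivations. In positive weight, the complex of derivations is the Hochschild complex of $A'^{\otimes p}$ with coefficients in $A'$, shifted by one. So we obtain a class $c\in H^{m+1}(G;\SL)$. Passing from a derivation to its underlying map takes $c$ to $\mu'$. By Proposition \ref{Ptheta}(1) and Lemma \ref{Lstrands},
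\[
c=\nu\,u^{(m+1)/2}h\quad\text{in }\Tate^{m+1}(\SL),\qquad\text{for some }\nu\in\kk^\times .
\]

We return to $A$. The module $V_\eps^{\otimes p}$ is induced from the external $p$-th power of $V[\eps]$ along the deformed product. So as an $A[\eps]$-module, it is the deformation of $V^{\otimes p}$ classified by the action of $c$. By the first observation, we may compute $N_a$ over the commutative algebra $A[\eps]$. Base change along its augmentation preserves traces. Put $n_a=\tr(g^a|V_0^{\otimes p})$. By Lemma \ref{Lcartan}, $N_a$ is sent to $n_a+\eps n'_a$, where $n'_a=\pm a\,\iota\tr(g^ac)$.

Let $\mathfrak m\subset H_*(R)$ be the ideal of classes with at least one circle. The elements of $\Sigma_p$ which commute with $g$ are the powers of $g$. So by Lemma \ref{Lkappa}, the Tate class of $h$ acts on $V_0^{\otimes p}$ as $\eta^{2p-2}\sum_ah_ag^a$, plus multiples of the $g^a$ with coefficients in $H_{>0}(R)\subset\mathfrak m$. For $a\neq0$, the series $n_a$ has one circle, and its term of degree $0$ is $N$. The series $n_0=N^{\otimes p}$ has $p$ circles and is the total Dyer-Lashof operation on $N$. The lowest term of $\iota n_0$ is therefore a non-zero multiple of $\beta Q^1N$.

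Since $h_{-1}=-h_1$, the parts of $n'_1$ and $n'_{-1}$ with $p$ circles are both congruent to $\zeta\,\iota n_0$ modulo $\mathfrak m^2$, where $\zeta=\pm\nu h_{-1}\eta^{2p-2}u^{(m+1)/2}$. Consider the part of $n_1'n_{-1}+n_1n'_{-1}$ with $p+1$ circles and homological degree $2p-3$. Modulo $\mathfrak m^3$, it is a non-zero multiple of $2\zeta N\cdot\beta Q^1N$, which is not zero.
\end{proof}

\section{Non-triviality of the differential}\label{Sdiff}
\begin{prop}\label{Prelation}
There is an integer $b$, independent of $M$, such that in $\CC(A_\eps)^t$
\[
\eta^b\bigl(F(\psi_1)+\eta^{4p}F(\psi_2)-2\eta^{4p}N_1N_{-1}F(1)\bigr)=0.
\]
\end{prop}
\begin{proof}
Let $f:X\to Y$ be a map of $A_\eps$-modules which is zero modulo $\eps$. It factors through $Y\otimes_{\kk[\eps]}(\eps)$. The $p$-fold multiplication on the ideal $(\eps)$ is strictly zero, so $f^{\otimes p}$ is equivariantly null. Hence the additive functor $H_0\CC(A_\eps)\to\CC(A_\eps)^t$ turns identities which hold modulo $\eps$ into exact identities.

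Put $E_\eps=V_\eps\otimes V_\eps^*$, and define $\lambda:E_\eps\to\fg$ by $\lambda(x)=\pm e_i\tr(\rho(e^i)x)$. By Lemma \ref{Lkappa} we can choose the sign so that $\lambda$ reduces to $\eta\kappa$. Modulo $\eps$ we then have $\eta^2C=(\lambda\otimes\lambda)C_{E_\eps}$ and $[\lambda x,\lambda y]=\eta^2\lambda[x,y]$. So the same identities hold in $\CC(A_\eps)^t$ for $\boldsymbol\lambda=\lambda^{\otimes p}$, with $\eta^{2p}$ in place of $\eta^2$. Moreover $\boldsymbol\lambda$ commutes with $\gamma$, and its source is $W\otimes W^*$ for $W=V_\eps^{\otimes p}$.

Let $F_W(\alpha)$ be defined like $F(\alpha)$, with $W\otimes W^*$ in place of $\mathbf g$. If the terms of $F(\alpha)$ have $w$ Casimirs and $n$ brackets, we obtain
\[
\eta^{2pw}F(\alpha)=\eta^{2pn}\boldsymbol\lambda^{\otimes I_{k+1}}F_W(\alpha).
\]
If $(w,n)$ are these numbers for $F(1)$, they are $(w,n)$ for $F(\psi_2)$ and $(w+2,n+4)$ for $F(\psi_1)$. The claim follows from Lemma \ref{Lgl}, with $b=2pw+4p$.
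\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Suppose $d_r=0$. Restriction to the module $\one[\eps]$ over the associative algebra $A_\eps=A[\eps]$ gives a map of algebras
\[
\mathrm{res}:\Hom_{\CC(A_\eps)}(\one,U)\to\End_A(\one)[\eps].
\]
The value of a class $x\in H_*(K)$ on $A_\eps$ is the value of $\theta x$ on $A[\eps]$. So by Proposition \ref{Ptheta}(2), the series $Z(\alpha)=\mathrm{res}\,z(\alpha)$ have no $\eps$-part.

We send $N_1N_{-1}$ to $\Hom(\one,U)$ by the unit of $U$, and write $\mathrm{res}(N_1N_{-1})=y+\eps y'$. Let $y'_j\in H_j(\End_A(\one))$ be the components of $y'$. They have weight $p-1$. The unit, followed by $\mathrm{res}$ and by the map $\End_A(\one)\to\End(\one)$ which forgets linearity, is the augmentation. So $y'_{2p-3}\neq0$ by Proposition \ref{Pvariation}. Let $j\leq2p-3$ be minimal with $y'_j\neq0$.

Compose the relation of Proposition \ref{Prelation} with the product of the two copies of $\tilde c$, and apply $\mathrm{res}$. In homological degrees at most $k$, we get
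\[
\eta^b\bigl(Z(\psi_1)+\eta^{4p}Z(\psi_2)-2\eta^{4p}(y+\eps y')Z(1)\bigr)=0.
\]
Since $m+j\leq m+2p-3=k$, we may take the $\eps$-part in degree $m+j$. It reads
\[
2\eta^{b+4p}\,y'_j\cdot\mathrm{res}(z_0)=0.
\]
The weight of this equation does not depend on $M$. If $M$ is larger than twice this weight, the equation contradicts Lemma \ref{Lregular}. Hence $d_r\neq0$.
\end{proof}

\section{Vassiliev's sequence and absolute non-formality}\label{Scor}
\begin{proof}[Proof of Corollary \ref{Cvassiliev}]
For $d\geq4$, Vassiliev's sequence ${}^V\!E$ and Sinha's sequence converge, and ${}^V\!E_1$ and $\EE_2$ are finite dimensional in each total degree \cite{vassiliev,sinha}. Sinha \cite{sinha} proved
\[
\Embbar_c(\RR,\RR^d)\simeq\Emb_c(\RR,\RR^d)\times\Omega^2S^{d-1}.
\]
Turchin \cite{turchin0,turchin} proved the corresponding isomorphism $\EE_2\cong{}^V\!E_1\otimes H^*(\Omega^2S^{d-1})$ over a field, preserving the total degree. If ${}^V\!E$ collapsed at the first page, $\EE_2$ would have the same dimension as $H^*(\Embbar_c(\RR,\RR^d))$ in each degree. This contradicts Theorem \ref{Tmain}. A $p$-local stable splitting of the filtration would imply this collapse, so there is none.
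\end{proof}

\begin{proof}[Proof of Corollary \ref{Cformal}]
We follow the argument for $d=2$ in \cite{moriya}. Theorem \ref{Tmain} holds over any field of characteristic $p$ by extension of scalars. It suffices to treat the operad $\mathcal O=C_*(E_d)$ without arity $0$. The map from $E_1$ gives a map from the planar operad $\mathcal A_\infty$ to $\mathcal O$. The associated Hochschild complex $\prod_{l\geq1}\mathcal O(l)[-l]$ is filtered by arity. From the second page on, its spectral sequence is dual to $\EE_j$, apart from the unit class.

Suppose that $\mathcal O$ is formal. Since $\mathcal A_\infty$ is cofibrant, we get the same spectral sequence from a map $\mathcal A_\infty\to H_*(\mathcal O)$. This map is given by elements $\mu_l\in H_{l-2}(E_d(l))$, where $\mu_2$ is a non-zero multiple of the product. Let $l>2$ be minimal with $\mu_l\neq0$. Then $\mu_l$ is a Hochschild cocycle of some weight $w$, and $l=2+w(d-1)>2w$. The normalized complex $K$ vanishes in this arity and weight, so $\mu_l$ is a coboundary. It can be removed by an $\mathcal A_\infty$-isotopy which does not change the lower terms.

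These isotopies converge in the arity filtration, and they induce filtered isomorphisms of Hochschild complexes. So we may assume $\mu_l=0$ for all $l>2$. The spectral sequence then collapses at the second page, contrary to Theorem \ref{Tmain}.
\end{proof}

\end{document}
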